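# Random-Edge needs exponentially many pivots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct linear programs with $d$ variables and at most $3d$ inequalities on which the simplex method with the Random-Edge rule makes $2^{\Omega(d)}$ pivots with probability $1-2^{-\Omega(d)}$. The best previous lower bound was $2^{\Omega(d^{1/4})}$. We also raise the lower bound for acyclic unique sink orientations of the $n$-cube from $2^{\Omega(\sqrt{n\log n})}$ to $2^{\Omega(n)}$. Both bounds are optimal up to the constant in the exponent. The linear programs use a Klee–Minty cube as an oscillator, which we analyse by strengthening the linear-speed argument of Balogh and Pemantle.

## 1. Introduction

Random-Edge moves from a vertex of a polytope along a uniformly random improving edge. On Klee–Minty cubes it takes quadratically many steps [GHZ, BP]. The best known general bounds are as follows.

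- For linear programs with $O(d)$ variables and constraints, Friedmann, Hansen and Zwick [FHZ] proved a lower bound of $2^{\Omega(d^{1/4})}$.
- An *acyclic unique sink orientation* (AUSO) of the $n$-cube is an acyclic orientation in which every face has exactly one sink. For AUSOs, Matoušek and Szabó [MS] proved a lower bound of $2^{\Omega(n^{1/3})}$. Hansen and Zwick [HZ] improved it to $2^{\Omega(\sqrt{n\log n})}$. The best upper bound is $O(1.8^n)$ [HPZ].

The Random-Facet rule needs only $2^{O(\sqrt{d\log d})}$ expected pivots when there are $O(d)$ constraints [K, MSW]. Whether Random-Edge is also subexponential has remained open, even for AUSOs; see [GT]. We show that it is not.

**Theorem 1.** There is a constant $a>0$ such that for every large $d$ there are a simple $d$-polytope with at most $3d$ facets, a linear objective that is nonconstant on every edge, and a starting vertex from which Random-Edge makes at least $2^{ad}$ pivots with probability at least $1-2^{-ad}$. The data are rational and have bit length polynomial in $d$.

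These polytopes are not cubes, so the next result needs a separate, much shorter proof (Section 7).

**Theorem 2.** For every large $n$ there are an AUSO of the $n$-cube and a starting vertex from which Random-Edge makes $2^{\Omega(n)}$ steps with probability $1-2^{-\Omega(n)}$.

Counting vertices shows that both exponents have the optimal order.

**Method.** Balogh and Pemantle [BP] run Random-Edge on the Klee–Minty cube with independent Poisson clocks. Because the clocks are exchangeable, a long block of improving coordinates tends to be cut at a random place before it can vanish at once. The cube is therefore consumed only at linear speed. We turn this idea into an exponential-moment estimate: a Klee–Minty $N$-cube whose objective is reversed at rate one keeps oscillating at rate $\Omega(N)$, with exponentially small failure probability.

Our program stores a counter in two memory banks, encoded by an error-correcting code. The oscillator keeps renewing constraints that lock one bank in place while the other is rewritten with the next integer. The banks then exchange roles. Trapping the walk by repeatedly reorienting a gadget goes back to [MS] and [FHZ], where each level of the counter has its own trap. The code lets one trap of linear size protect the whole counter.

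In Sections 2–6, "whp" means with probability $1-e^{-\Omega(N)}$.

## 2. The driven Klee–Minty chain

For $x\in\{0,1\}^{\{0,\dots,N\}}$ put $s_j=x_0\oplus\dots\oplus x_j$. In the *driven chain*, $x_0$ flips at rate 1, and each $x_j$ with $j\ge1$ flips at rate 1 while $s_j=1$. Without the flips of $x_0$, the process $s$ is the chain of [BP].

For $0\le r\le N$ let $k_r=x_1+\dots+x_r$ and $o_r=s_1+\dots+s_r$. Put $\delta=2^{-15}$, $z=8^{\delta/2}$ and
$$\psi_r=\frac{8^{-k_r}}{\sqrt{o_r+1}},\qquad \Psi=\sum_{r=0}^N z^r\psi_r .$$
Finally, put
$$K_0=1+\frac8{z-1},\quad \gamma=\frac1{2K_0},\quad V=\Psi^\gamma,\quad \Theta=z^{\gamma N/9},\quad \alpha=\frac{\delta}{10}.$$

**Lemma 3.** Fix constants $h,K>0$, and start the driven chain in a state with $V\le\Theta^2$. Then whp:

1. $V\le\Theta$ at all times in $[N,KN]$.
2. In each window $[ih,(i+1)h]\subset[0,KN]$, $i\in\mathbb Z$, the bit $s_N$ spends time at least $\alpha h/16$ in each of its two values.

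*Proof.* We first show that the generator $\mathcal G$ satisfies
$$\mathcal GV\le -V/2+K_1 \tag{1}$$
for an absolute constant $K_1$.

Fix $r$ with $o=o_r\ge1$. Let $i_1<\dots<i_o$ be the positions of the ones of $s$ in $[1,r]$, and let $\ell_j=r-i_j+1$. A flip at $i_j$ complements $s$ from $i_j$ onward. So the new value $o'$ of $o_r$ satisfies
$$o'+1\ge\max(j,\ \ell_j-o).$$
We sum the new values of $\psi_r$ over these $o$ flips, in three groups.

*Flips that increase $k_r$* contribute at most $8^{-k_r-1}\sum_{j\le o}j^{-1/2}\le\frac14\,8^{-k_r}\sqrt o$.

For a flip that decreases $k_r$, let $n_j$ be the number of ones of $x$ in $[i_j,r]$. These $n_j$ are distinct positive integers. Call the flip *sparse* if $n_j\le\delta\ell_j$, and *dense* otherwise.

*Sparse flips.* At most $2\delta o$ of them have $\ell_j\le2o$, and their values $j^{-1/2}$ sum to at most $2\sqrt{2\delta o}$. The others have $o'+1\ge\ell_j/2\ge n_j/(2\delta)$, so their values $(o'+1)^{-1/2}$ also sum to at most $2\sqrt{2\delta o}$. The total contribution is at most $8^{1-k_r}\cdot4\sqrt{2\delta o}=\frac14\,8^{-k_r}\sqrt o$.

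The first two groups together contribute at most $\frac34o_r\psi_r$.

*Dense flips.* A dense flip at $i=i_j$ has $j=o_{i-1}+1$. It therefore contributes at most $8z^{-2(r-i+1)}\psi_{i-1}$. Multiplying by $z^r$ and summing over all $i\le r$ gives at most $8\Psi/(z-1)$.

Put $Y=\Psi^{-1}\sum_r z^r(o_r+1)\psi_r\ge1$. We have shown that the flips of $x_1,\dots,x_N$ contribute at most $(K_0-Y/4)\Psi$ to $\mathcal G\Psi$. By concavity they contribute at most $(1/2-\gamma Y/4)V$ to $\mathcal GV$.

A flip of $x_0$ multiplies $\psi_r$ by
$$\sqrt{\frac{o_r+1}{r-o_r+1}}\le\frac{o_r+1}{\sqrt{r+1}}. \tag{2}$$
Define $\tau$ by $\tau^\gamma=\gamma/4$. Treating the terms with $r<\tau^{-2}$ separately, the new value of $\Psi$ is at most $\tau Y\Psi+O(1)$. Hence the new value of $V$ is at most $\gamma YV/4+K_1$. This proves (1).

By (1), $V_t+K_1(KN-t)$ is a nonnegative supermartingale on $[0,KN]$. So whp $V<\Theta^3$ throughout this interval. Also $\mathbb EV_N\le e^{-N/2}\Theta^2+2K_1=O(1)$. The same maximal inequality, applied from time $N$, gives assertion 1.

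For large $N$, the bound $V<\Theta^3$ implies $8^{-k_N}<z^{-N/2}$, that is, $k_N>\delta N/4$. Each one of $x$ marks a change in $s$, so $o_N\ge(k_N-1)/2\ge\alpha N$. Every transition flips $s_N$. Thus $s_N$ flips at a rate between $\alpha N$ and $2N$.

Suppose that these rate bounds hold and that some value is occupied for less than $\alpha h/16$ in a window. The integrated rate of exits from that value is then at most $\alpha hN/8$, and the integrated rate of entries is at least $\alpha hN/2$. Each count is a unit Poisson process evaluated at its integrated rate, and the two counts differ by at most one. This has probability $e^{-\Omega(N)}$. A union bound over the windows gives assertion 2. ∎

## 3. A code

We use Spielman's recursive code [S] with the linear relaxation of parity checks from [FWK].

**Lemma 4.** There is an absolute constant $\nu\in(0,1)$ with the following property. For $L$ a power of two and $N=4L$, there are codewords $w(m)\in\{0,1\}^N$, $0\le m<2^L$, and a family $\mathcal F$ of $O(N)$ affine functions such that:

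1. The first $L$ bits of $w(m)$ are the binary digits of $m$, and a Boolean circuit of size $O(N)$ computes $w(m)$ from them.
2. Each $\ell\in\mathcal F$ has bounded integer coefficients and involves at most 13 coordinates. It is at most 1 on $[0,1]^N$ and at most 0 on codewords.
3. If $b\in[0,1]^N$ satisfies $\ell(b)\le0$ for all $\ell\in\mathcal F$ and differs from a codeword $w$ in fewer than $\nu N$ coordinates, then $b=w$.

*Proof.* Let $\delta_0=1/(200e^5)$. For even $n$, join $n$ columns of degree 6 to $n/2$ rows of degree 12 by a random matching of half-edges. For $s\le\delta_0n$, the probability that some $s$ columns have at most $4s$ neighbours is at most
$$\binom ns\binom{n/2}{4s}(8s/n)^{6s}\le(64e^5s/n)^s\le3^{-s}.$$
These bounds sum to less than 1. A set with $6s$ edges and more than $4s$ neighbours has at least $2s$ neighbours joined to it by exactly one edge. So there is a binary $(n/2)\times n$ matrix $H_n$, with at most 12 ones per row, in which every set of $s\le\delta_0n$ columns meets at least $2s$ rows exactly once.

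Over $\mathbb F_2$, define $\mathrm{Enc}_1(y)=(y,y,y,y)$, with no checks. For $L\ge2$ define
$$\mathrm{Enc}_L(y)=(y,y',y''),\qquad y'=\mathrm{Enc}_{L/2}(H_Ly),\quad y''=H_{2L}y'.$$
The checks are those of the inner code, the equations saying that $y'$ begins with $H_Ly$, and the equations $y''=H_{2L}y'$. There are $O(L)$ checks, each on at most 13 coordinates, and encoding takes $O(L)$ operations.

We claim that a nonempty set $S$ of coordinates that meets no check exactly once has $|S|\ge\delta_0L$. This is trivial for $L=1$. Let $L\ge2$ and suppose $|S|<\delta_0L$.

- If $S$ misses $y'$, then it also misses $y''$. Some row of $H_L$ then gives a check that meets $S$ exactly once.
- Otherwise $S$ has at least $\delta_0L/2$ coordinates in $y'$, by induction. At least $\delta_0L$ rows of $H_{2L}$ meet these coordinates exactly once. Each such row forces its coordinate of $y''$ into $S$.

Both cases are contradictory, which proves the claim.

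Take $\nu=\delta_0/4$. For each check $J$ and each $p\in\{0,1\}^J$ of odd weight, put into $\mathcal F$ the function $1-\sum_{j\in J}|b_j-p_j|$, which is affine on the cube. Assertions 1 and 2 are clear. If $b\ne w$ in assertion 3, some check contains exactly one coordinate $j$ where they differ. Taking $p$ to be $w|_J$ with bit $j$ flipped gives $\ell(b)=|b_j-w_j|>0$. ∎

## 4. The linear program

### 4.1 Conventions

We maximize $c\cdot y$ subject to inequalities $a\cdot y\le\beta_a$ in $\mathbb R^d$. A *basis* is a set of $d$ linearly independent constraints that are tight at a feasible point. Its members are called *basic*. The multipliers are defined by $c=\sum_a\lambda_aa$, with $\lambda_a=0$ for nonbasic $a$.

A pivot *releases* one basic constraint and keeps the others tight. It moves until another constraint blocks the motion and enters the basis. The step may have length zero.

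As in [BP], each basic constraint has a rate-one Poisson clock. When the clock rings, the constraint is released if its multiplier is negative and kept if it is positive. On a simple polytope with no zero multipliers, the jump chain is Random-Edge.

Our program is degenerate, and we analyse it for *every* fixed way of resolving zero multipliers and ties among blocking constraints. This suffices. Relax the constraints outside the starting basis by $\zeta,\zeta^2,\dots$, and add $(\zeta,\dots,\zeta^d)$ to $c$. For small $\zeta>0$ this standard perturbation gives a simple polytope with no zero multipliers. Nonzero multipliers keep their signs, and every pivot of the perturbed program is a pivot of the original one.

The parameters are chosen in the following order: absolute integer constants $R$ and $K$ (fixed in Section 6), a large $N=4L$, then $\kappa,\omega,C$ (defined below), and finally a small $\varepsilon>0$. **Constants in terms $O(\varepsilon^k)$ may depend on all earlier parameters.** Other implied constants are absolute. Norms are $\ell_1$ norms.

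### 4.2 Banks

A *bank* is a copy of a polytope $Q\subset\mathbb R^q$ with three kinds of variables.

- **Bits** $b_1,\dots,b_N$, with $0\le b_j\le1$. Put $\operatorname{val}=\sum_{j\le L}2^{j-1}b_j$.
- **Buffers** $\eta_\ell$ for $\ell\in\mathcal F$, with
$$\eta_\ell\ge0,\qquad \eta_\ell\ge\ell(b),\qquad \eta_\ell\le2 .$$
Put $E=\sum_\ell\eta_\ell$.
- **Pins.** For each index $j\le N$, each *gauge* $g\in\{b_j,\,1-b_j,\,E\}$ and each *sign* $\sigma=\pm1$, there are $R$ variables $\xi$, each with
$$\xi\le g,\qquad \xi\le\varepsilon,\qquad \xi\ge-\varepsilon .$$

A buffer or pin is *at rest* if its third constraint is basic. Its other two constraints are then slack. A pin is *engaged* if $\xi\le g$ is basic. Pins with gauge $E$ are called *$E$-pins*.

Call a nonzero $\Delta\in\mathbb R^q$ *elementary* if it is annihilated by $q-1$ independent functionals chosen from $\operatorname{val}$ and the rows of $Q$. Up to scale there are finitely many such vectors, and they do not depend on $\varepsilon$. So there is $\kappa\in(0,1)$ such that:

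> **(F)** On an elementary $\Delta$, each coordinate, and also $E(\Delta)$, is either zero or at least $\kappa\|\Delta\|$ in absolute value.

Put $C=\lceil2^{L+3}/\kappa\rceil$. Let $D$ bound the subdeterminants of the matrix of $Q$, and put $\omega=1/(2D^2)$. Pins have range $2\varepsilon$, so for small $\varepsilon$ property (F) implies:

> **(L)** An elementary displacement within $Q$ that changes $\operatorname{val}$ by at least $\omega/2$ moves no pin.

### 4.3 The remaining variables

Take two banks, numbered $i=0,1$, and add the following variables. Each bracket $[\cdot]$ is a linear form to be specified.

- A variable $\theta\ge-1$, with the two **load constraints**
$$\theta\le\operatorname{val}(b^i)+i\omega+[\cdot]\qquad(i=0,1).$$
- For each bank and each $j\le L$, a **reader** $r$, with
$$r\le1-b_j+[\cdot],\qquad r\le\varepsilon,\qquad r\ge-\varepsilon .$$
It is *at rest* if its third constraint is basic.
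- **Gates** $u$, each with $0\le u\le U_u+[\cdot]$. A gate is *on* if its upper constraint is basic and *off* if its lower constraint is basic. The gates form a deformed product in the sense of [AZ].

The multipliers of the constraints that contain brackets are called *signals*. Write $\lambda_0,\lambda_1$ for those of the load constraints. The variable $\theta$ has objective coefficient 1 and occurs in no bracket.

For any other variable $y$, let $\mu_{a,y}$ be its coefficient in the bracket of constraint $a$. Define the *force* on $y$ by
$$F(y)=c_y+\sum_a\mu_{a,y}\lambda_a .$$
**Prescribing every force as an affine function of the signals thus defines the objective and all the brackets.** If $\bar a$ denotes row $a$ with its bracket deleted, the multiplier equations read
$$F(y)=\sum_a\lambda_a\bar a_y. \tag{3}$$
In particular, a gate has signal $F(u)$ when on and $0$ when off. When its clock rings, it turns on if $F(u)>0$ and off if $F(u)<0$.

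### 4.4 The forces

**Timers.** Bank $i$ has $T=6KN$ timer gates, with signals $v_{i,1},\dots,v_{i,T}$. Put $v_{i,0}=\lambda_i$ and $v_{i,T+1}=0$. The force on gate $k$ is $v_{i,k-1}-\varepsilon^6$. Define
$$\pi_{i,k}=v_{i,k}-v_{i,k+1}\qquad(0\le k\le T).$$
A timer is at *position* $k$ if exactly its first $k$ gates are on. Divide the positions into six consecutive *phases* of $KN$ positions each, adding position $T$ to phase 6.

**Oscillator.** There are $N$ oscillator gates, with forces $f_1,\dots,f_N$ given by
$$f_1=\sum_{i,k}(-1)^k\pi_{i,k},\qquad f_{j+1}=f_j-2\,(\text{signal of oscillator gate }j).$$
Put $\varphi=f_{N+1}$.

**Circuits.** For each bank take a circuit of $O(N)$ AND and NOT operations that computes $w(m+1\bmod 2^L)$ from the digits of $m$. Its inputs are the signals of that bank's readers. Represent NOT $X$ by $1-X$. Represent $X$ AND $X'$ by the signal of a new gate with force $X+X'-1$. If the outputs are $W_1,\dots,W_N$, then bit $j$ of the *other* bank receives the force term $\varepsilon^3(2W_j-1)$.

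**Pins.** A pin of sign $\sigma$ receives the force term $-C(1+\sigma\varphi)/2$.

**Schedule.** In addition, each reader, bit, buffer and pin $y$ receives the force term $\sum_{i,k}S_{i,k}(y)\pi_{i,k}$. The number $S_{i,k}(y)$ is read from the table below, where $A$ is bank $i$, $B$ is the other bank, and the column is the phase of $k$.

| Phase | 1 | 2 | 3 | 4 | 5 | 6 |
|---|---|---|---|---|---|---|
| readers of $A$ | $1$ | $1$ | $1$ | $1$ | $-1$ | $-1$ |
| bits of $A$ | $0$ | $0$ | $0$ | $0$ | $0$ | $0$ |
| buffers of $A$ | $-\varepsilon^4$ | $-\varepsilon^4$ | $-\varepsilon^4$ | $-\varepsilon^4$ | $-\varepsilon^4$ | $\varepsilon^4$ |
| pins of $A$ | $1$ | $1$ | $1$ | $1$ | $1$ | retract |
| readers of $B$ | $-1$ | $-1$ | $-1$ | $-1$ | $-1$ | $-1$ |
| bits of $B$ | $\varepsilon^2\nabla\operatorname{val}$ | $0$ | $0$ | $0$ | $0$ | $0$ |
| buffers of $B$ | $\varepsilon^4$ | $\varepsilon^4$ | $-\varepsilon^4$ | $-\varepsilon^4$ | $-\varepsilon^4$ | $-\varepsilon^4$ |
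| pins of $B$ | retract | retract | retract | $\varepsilon^5$ | $\varepsilon^5$ | $\varepsilon^5$ |

Here "retract" means $-C^2$ for $E$-pins and $-1$ for the other pins.

**The bounds $U_u$.** Order the gates so that the force on each gate uses no signal of that gate or of a later one. Then a gate's bracket contains only later gates, readers and bank variables. Working backwards, let $U_u$ be $\varepsilon^3$ plus the triangle-inequality bound on the absolute value of its bracket. Then $0<U_u+[\cdot]\le2U_u$, so the two constraints of a gate are never both tight.

Pins and readers have absolute value at most $\varepsilon$. Bits and buffers occur in brackets with coefficients $O(\varepsilon^2)$. Hence **every bracket is $O(\varepsilon)$** on the feasible region. The brackets of readers and circuit gates contain only circuit gates and $O(\varepsilon^3)$ multiples of bits, so those brackets are $O(\varepsilon^3)$.

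The program is bounded. It has $d=\Theta(N)$ variables and at most $3d$ constraints.

## 5. Individual pivots

### 5.1 The shape of a basis

Call the value of $\operatorname{val}$ at a vertex of $Q$ a *vertex value*. Every integer in $[0,2^L-1]$ is one. By Cramer's rule, each vertex value is within $O(\varepsilon)$ of a rational with denominator at most $D$. So any two vertex values $v,v'$ satisfy
$$|v-v'-\omega|\ge\omega-O(\varepsilon). \tag{4}$$
Consequently, if both load constraints are tight, the two banks cannot both have vertex values.

Call a basis *regular* if it contains a load constraint and each bank has either $b\in\{0,1\}^N$ or all its readers at rest. In a regular basis, $\theta\ge-1$ is slack, and each gate and reader has at most one tight constraint. By (4), the banks and the load constraints together supply at most $2q+1$ basic constraints. Counting shows that each gate and reader has exactly one basic constraint, and that there are only two possibilities.

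- **Type I.** Each bank has $q$ basic constraints, and exactly one load constraint is basic. Its bank is called *loaded*.
- **Type II.** Both load constraints are basic. One bank, called *loaded*, has $q$ basic constraints, and the other has $q-1$.

Write $A$ for the loaded bank and $B$ for the other one. The equation for $\theta$ gives $\lambda_A+\lambda_B=1$. In type II, $B$ does not have a vertex value, so its readers are at rest. In particular, a bank with $b\in\{0,1\}^N$ always has $q$ basic constraints.

Define the *effective force* $G\in\mathbb R^q$ on bank $i$ as follows. Take the vector of forces on its variables, add $\lambda_i\nabla\operatorname{val}$, and subtract each reader's signal from the coordinate of its bit. By (3), $G=\sum\lambda_aa$, summed over the bank's basic constraints. A released constraint has nonpositive multiplier. So the bank's component $\Delta$ of any pivot direction satisfies
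$$G\cdot\Delta\ge0. \tag{5}$$

In type II, the basic constraints of $B$ define an edge of $Q$. By (4), the current value of $\operatorname{val}$ differs by at least $\omega/2$ from its value at either endpoint. Normalize the edge direction $e$ by $\operatorname{val}(e)=1$. By (L), **$e$ has no pin components**.

Every signal is at most $1+|\lambda_B|$ in absolute value, up to a factor independent of $\varepsilon$. So the equation $G\cdot e=0$ gives $|\lambda_B|\le O(\varepsilon^2)(1+|\lambda_B|)$. Hence $\lambda_B=O(\varepsilon^2)$.

Suppose now that $A$'s timer is at position $k$. Then $\pi_{A,k}=1$ and all other $\pi_{i,k'}$ are $0$, up to errors $O(\varepsilon^6)$ in type I and $O(\varepsilon^2)$ in type II. Likewise $\varphi=\pm1$ up to these errors. Thus the schedule applies the column of the current phase. In type II during phase 1, the equation $G\cdot e=0$ now gives
$$\lambda_B=-\varepsilon^2+O(\varepsilon^3)<0. \tag{6}$$

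For the rest of this section we make the following assumption, which Section 6 maintains.

> **(H)** The basis is regular, $A$'s timer is at some position, and the basis has type I unless the phase is 1.

Under (H), the only gate of $A$'s timer that can switch is the next one, so this timer advances at rate 1. Since $\lambda_B\le0$, all gates of $B$'s timer have negative force.

Let $x_j=1$ if oscillator gate $j$ is on, and let $x_0=1$ if $f_1>0$. Then $f_{j+1}=(-1)^{x_j}f_j$. Gate $j$ can switch exactly when $f_{j+1}>0$, that is, when $s_j=1$. Each step of $A$'s timer flips $x_0$. Thus **the oscillator runs the driven chain of Section 2, and $\varphi>0$ exactly when $s_N=1$.**

### 5.2 Holding a codeword

A bank *sits at* a codeword $w$ if $(b,\eta)=(w,0)$. Its gauges are then 0 or 1, so each pin has exactly one basic constraint.

Suppose that the table entry for its pins is $1$ or $\varepsilon^5$. A pin with gauge 0 then changes state only when its own constraint's clock rings. After the ring it is engaged if $\sigma\varphi<0$, and at rest if $\sigma\varphi>0$.

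For each index $j$, two of the three gauges vanish. With the two signs, this gives four groups of $R$ pins. Call $j$ *covered* if each of these four groups contains an engaged pin. The bank is *locked* if fewer than $\nu N$ indices are uncovered, and *firmly locked* if fewer than $\nu N/2$ are.

**Lemma 5.** Suppose that a bank sits at $w$ and its pins have table entry $1$ or $\varepsilon^5$. The next pivot does not change its $(b,\eta)$ if either of the following holds.

1. The bank is locked.
2. It is bank $B$, the phase is 4, its readers are at rest, and the circuit writing to it has output $w+O(\varepsilon^2)$.

*Proof.* Suppose that the displacement $\Delta$ changes $(b,\eta)$. The released constraint then belongs to this bank, so $\Delta$ is elementary. It is not a pin's constraint, since releasing one of those moves no other variable of the bank. So the engaged pins follow their gauges and the other pins stay fixed. By feasibility, no engaged pin decreases.

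In case 1, the engaged pins with $\sigma\varphi>0$ have force at most $-C/2$. If none of them increases, then $E$ stays 0 and all covered bits stay fixed. Lemma 4(3) then shows that $(b,\eta)$ does not change. So one of them increases, by at least $\kappa\|\Delta\|$. The bits, the buffers and the pins of the other sign have effective force at most $2^{L+1}$ in absolute value. Therefore
$$G\cdot\Delta\le(2^{L+1}-\kappa C/2)\|\Delta\|<0,$$
contradicting (5).

In case 2, bits can move only away from $w$, buffers can only increase, and every pin has force at most $2\varepsilon^5$. Hence
$$G\cdot\Delta\le-\tfrac12\varepsilon^3\|\Delta_b\|-\tfrac12\varepsilon^4\|\Delta_\eta\|+O(\varepsilon^5)\big(\|\Delta_b\|+\|\Delta_\eta\|\big)<0,$$
which again contradicts (5). ∎

### 5.3 Clearing a bank

Call a bank *safe* if $E=0$ or all its $E$-pins are at rest.

**Lemma 6.** If a safe bank's pins have table entry "retract", then the bank is still safe after the next pivot.

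*Proof.* Pins at rest have positive multipliers and stay at rest. So assume that $E=0$ and that some $E$-pin is not at rest.

Every pin has a basic constraint. For bank $B$ in type II this holds because $e$ has no pin components. Since $E=0$, each $E$-pin has exactly one basic constraint, and some $E$-pin is engaged.

Suppose that the pivot direction has $E(\Delta)>0$. If the bank is $B$ in type II, the engaged pin shows that $E(e)=0$. In that case replace $\Delta$ by $\Delta-\operatorname{val}(\Delta)e$, which changes neither $E(\Delta)$ nor $G\cdot\Delta$. In all cases $\Delta$ is now elementary.

The released constraint is not that of an $E$-pin, since otherwise $\Delta$ would be supported on that pin. So every engaged $E$-pin increases by $E(\Delta)\ge\kappa\|\Delta\|$, and the other $E$-pins stay fixed. The $E$-pins have force at most $-C^2/2$. All other coordinates of $G$ are at most $2C$ in absolute value. Thus $G\cdot\Delta\le(2C-\kappa C^2/2)\|\Delta\|<0$, contradicting (5). ∎

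Call a bank *cleared* if all its pins and buffers are at rest and $b_1=\dots=b_L=1$.

**Lemma 7.** Consider $B$ in phase 1 or $A$ in phase 6. Suppose that this bank is safe, its readers are at rest, and the basis has type I. Stop the process if the phase ends or the basis ceases to be regular of type I. Then whp the bank is cleared, or the process is stopped, within time $K_2N$. The constant $K_2$ depends only on $R$.

*Proof.* The force on each pin and buffer points towards rest, so variables at rest stay there. By Lemma 6, each $E$-pin is engaged or at rest. An engaged one goes to rest at its first ring. Whp all have done so within time $N$.

Call the remaining pins and buffers that are not at rest *active*, and let $M$ be their number. Within the bank, an active variable now occurs in no basic constraint other than its own. Its own constraints involve only itself and at most 13 bits. Either one or two of them are basic, and we call the variable *single* or *double* accordingly.

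By (3), the constraint of a single variable has negative multiplier. Releasing it moves no other bank variable and brings this one to rest. The two multipliers of a double variable have negative sum, so at least one of them is negative. Releasing either constraint leaves that variable single.

While $M\ge1$ is unchanged, we therefore have three rate bounds.

- If some variable is single, $M$ decreases at rate at least 1.
- If none is single, a single variable appears at rate at least $M$.
- The process passes from having a single variable to having none at rate at most $13M$.

To see the last bound, note that such a transition must release the bound of a bit. If that bit occurs in no constraint of an active variable, it simply moves to its opposite bound. At most $13M$ bits remain.

Before $M$ next decreases, the expected time spent with a single variable is thus at most 1. The expected number of intervals without one is at most $1+13M$, and each has expected length at most $1/M$. From any state, the expected time until $M$ decreases or the process stops is therefore at most 15.

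So in each time interval of length 30 this happens with conditional probability at least $1/2$. Initially $M=O(RN)$, and a Chernoff bound shows that whp $M=0$ within time $O(RN)$.

Finally, $b_1,\dots,b_L$ have positive effective force. Each of them that is at 0 moves to 1 at its next ring, and stays there. ∎

## 6. Proof of Theorem 1

Call a regular basis an *$m$-start* if:

- the loaded bank $A$ sits at $w(m)$ and is firmly locked, and its timer is at position 0;
- the other bank $B$ is safe, and its readers are at rest;
- the oscillator has $V\le\Theta^2$.

**Proposition 8.** For suitable constants $R$ and $K$ and all $m\le2^L-3$, the process started from any $m$-start whp reaches an $(m+1)$-start.

*Proof.* The *handover* is the first pivot that changes the loaded bank. We assign one clock to each gate, reader and pin, and use it whenever that variable has exactly one basic constraint. This does not change the law of the process.

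**The timer and the oscillator.** Use the clocks of $A$'s timer and of the oscillator to define a rate-one Poisson process and the chain that it drives. Continue the Poisson process independently after its $T$-th step. These two processes agree with the actual timer and oscillator as long as (H) holds, the handover has not occurred, and the timer has not run out. They are independent of the pins' clocks.

Whp each block of $KN$ timer steps takes time between $KN/2$ and $2KN$. Whp the conclusions of Lemma 3 also hold on $[0,13KN]$, with $h=\nu/16$.

**The pins.** Condition on such a trajectory, and consider two consecutive windows of length $h$. Call a pin *good* if its clock rings exactly once in the two windows, and this ring falls in the first window at a time when $\sigma\varphi<0$. Pins are good independently, each with probability at least $p_0=e^{-2h}\alpha h/16$.

Choose $R$ so that $4(1-p_0)^R\le\nu/4$. Use the codeword $w(m)$ for $A$ and $w(m+1)$ for $B$ to determine the four groups of each index. By Chernoff and union bounds, whp for every pair of consecutive windows and each bank, fewer than $\nu N/2$ indices have a group with no good pin. Therefore:

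> **(P)** Suppose that a bank has sat at its codeword, with pin entry $1$ or $\varepsilon^5$, since the beginning of the previous window. Then it is firmly locked.

For the very first window, choose one engaged pin in each group of each covered index of $A$. The probability that one of an index's four chosen pins rings in this window is at most $4h=\nu/4$. So whp fewer than $\nu N/2$ indices lose their cover during it.

We now follow the phases, by induction over the pivots. Each task below is whp finished within time $K_3N$ of the start of its phase, where $K_3$ depends only on $R$. We choose $K>2K_3$, so that each task is finished before its phase ends. We repeatedly use the fact that whp any given $O(N)$ clocks all ring within time $N$.

**Throughout phases 1–5.** By Lemma 5(1), (P) and the estimate for the first window, $A$ stays locked at $w(m)$. The readers of $B$ stay at rest. The load constraint of $A$ stays basic because $\lambda_A>0$. So the basis stays regular. By (4), no handover occurs while $A$ has an integer value.

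**Phase 1: clearing $B$ and reading $A$.** If the basis has type II, then by (6) the load constraint of $B$ is released at its first ring. The basis then has type I.

It cannot return to type II in this phase. By (4), that would require an elementary displacement of $B$ with $\operatorname{val}(\Delta)\le-\omega/2$. Such a displacement moves no pin, by (L). Hence $G\cdot\Delta=\varepsilon^2\operatorname{val}(\Delta)+O(\varepsilon^3)<0$, contradicting (5).

By Lemmas 6 and 7, $B$ becomes cleared. Its timer gates turn off at their first rings, and they remain off until the handover.

The readers of $A$ have positive force. After one ring, a reader's basic constraint is its first one if $b_j=1$ and its second one if $b_j=0$. Its signal is then $b_j+O(\varepsilon^2)$.

Now wait for one ring of each gate of $A$'s circuit, in topological order. This takes a sum of $O(N)$ independent unit exponential times. By induction, each gate's signal is thereafter its Boolean value plus $O(\varepsilon^2)$. A gate whose ideal force is 0 may keep switching, but its signal is $O(\varepsilon^2)$ in both states. So the output is $w(m+1)+O(\varepsilon^2)$, and this persists through phase 4.

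**Phase 2: writing $B$.** The pins and buffers of $B$ remain at rest. The force on bit $j$ is $\varepsilon^3(2w(m+1)_j-1)+O(\varepsilon^5)$. So after one ring each bit equals $w(m+1)_j$.

The first $L$ bits start at 1 and move only towards their targets. Hence $\operatorname{val}(b^B)\ge m+1$ throughout, and the load constraint of $B$ stays slack.

**Phase 3: lowering the buffers.** Each buffer of $B$ has one basic constraint, with multiplier $O(\varepsilon^4)$. So the bounds on the bits keep positive multipliers. At its first ring, each buffer falls from 2 to 0. Its new basic constraint has positive multiplier. At the end of the phase, $B$ sits at $w(m+1)$.

**Phase 4: locking $B$.** By Lemma 5(2), $B$ stays at $w(m+1)$. By (P), it is firmly locked after time $2h$. From then until the handover, Lemma 5(1) and (P) keep it firmly locked at $w(m+1)$. In particular, the basis has type I until the handover, so (H) is maintained.

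**Phase 5: withdrawing the readers.** Each reader of $A$ goes to rest at its first ring. From now on the basis is regular wherever $A$ moves.

**Phase 6: releasing $A$.** Initially $A$ has $E=0$, so by Lemma 6 it stays safe. Suppose that no handover occurs within time $K_2N$. By Lemma 7, $A$ is then whp cleared. Its tight load constraint gives $\theta\ge2^L-1-O(\varepsilon)$. But the load constraint of $B$ gives $\theta\le m+1+\omega+O(\varepsilon)$. This is impossible, since $m\le2^L-3$ and $\omega\le1/2$.

So the handover occurs. The newly loaded bank is firmly locked at $w(m+1)$, and its timer is at position 0. The other bank is safe, and its readers are at rest.

Just before the handover we have $V\le\Theta$, by Lemma 3(1). The handover switches no gate, but it may flip $x_0$. By (2), this leaves $V\le\Theta\sqrt{N+1}\le\Theta^2$. We have reached an $(m+1)$-start. ∎

**The starting basis.** Put bank 0 at $w(0)$, with its bit bounds and the constraints $\eta_\ell\ge0$ basic. Engage all its pins with gauge 0, and put its other pins at rest. In bank 1, set all bits to 1 and put all buffers and pins at rest. Put all readers at rest. Turn the oscillator gates on and all other gates off. Make the load constraint of bank 0 basic.

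This is a triangular system with a feasible solution, and $\Psi\le\sum_r(z/8)^r\le2$. So it is a $0$-start.

**Conclusion.** Let $e^{-a_0N}$ bound the failure probability in Proposition 8. By the strong Markov property, the process completes $\min(2^L-2,\lfloor e^{a_0N/2}\rfloor)$ rounds with probability at least $1-e^{-a_0N/2}$. Each round contains a pivot.

For a given large $d$, take the largest power of two $L$ for which the construction has at most $d$ variables. Pad it with independent variables in $[0,1]$ that start at their optimum. Then $N=\Theta(d)$. Apply the perturbation of Section 4.1.

Finally, $D$, $1/\kappa$, $C$ and all constants in the terms $O(\varepsilon^k)$ are at most $2^{\mathrm{poly}(N)}$. Indeed, they arise from determinants and from affine recurrences of length $O(N)$. So $\varepsilon$, and then $\zeta$, can be chosen with polynomial bit length. This proves Theorem 1. ∎

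## 7. Proof of Theorem 2

Identify the vertices of the cube with the subsets of $[n]$. Put $r=\lfloor n/40000\rfloor$ and $M=\lfloor e^{r/12}\rfloor$. Choose independent uniform sets $A_1,\dots,A_M$ of size $90r$, taken alternately from the two halves of $[n]$. Consecutive sets are disjoint.

Each pairwise intersection has mean less than $r/2$, so it exceeds $r$ with probability at most $e^{-r/6}$. We may therefore fix sets whose pairwise intersections all have size at most $r$. For $i<M$ define
$$\mathcal R_i=\{x:\ |x\cap A_i|>3r,\ \ |x\setminus(A_i\cup A_{i+1})|\le r\}.$$
If $y\in\mathcal R_i$ and $j\notin\{i,i+1\}$, then $|y\cap A_j|\le3r$. Hence
$$x\subseteq y\in\mathcal R_i\ \text{ and }\ x\in\mathcal R_j\quad\Longrightarrow\quad j\in\{i,i+1\}. \tag{7}$$
In particular, the regions $\mathcal R_i$ are disjoint. Each $\mathcal R_i$ is a union of faces with direction set $A_{i+1}$. Direct the edges of these faces upward, towards the larger set, and direct all other edges downward. This is a reorientation of subcubes, as in [SS].

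**Unique sinks.** Let $I(x)=A_{i+1}$ for $x\in\mathcal R_i$, and let $I(x)=\emptyset$ outside the regions. The set of outgoing directions at $x$ is $s(x)=x\oplus I(x)$. By [SW], every face has a unique sink if and only if $(s(x)\oplus s(y))\cap(x\oplus y)\ne\emptyset$ for all $x\ne y$.

If this intersection is empty, then $x\oplus y\subseteq I(x)\oplus I(y)$. So the face through $x$ with directions $I(x)$ meets the face through $y$ with directions $I(y)$. The function $I$ is constant on each of these faces. Thus $I(x)=I(y)$, and therefore $x=y$.

**Acyclicity.** A directed cycle contains an upward edge, so it visits a region. By (7), the indices of the regions it visits never decrease. So it visits only one region $\mathcal R_i$. All its upward edges, and hence all its edges, have directions in $A_{i+1}$. It therefore lies in one of the faces directed upward, which is impossible.

**Running time.** Give the coordinates independent rate-one clocks. Suppose that the walk is in $\mathcal R_i$, with $i\le M-2$ and $|x\cap A_i|\ge6r$. Each estimate below fails with probability $e^{-\Omega(r)}$.

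Inside $\mathcal R_i$, elements of $A_{i+1}$ are inserted when their clocks ring, and all other elements are deleted when theirs ring. The walk leaves the region when $|x\cap A_i|$ falls to $3r$. This takes time at least $1/2$, since $e^{-1/2}>1/2$. Since $1-e^{-1/2}>1/3$, on leaving we have
$$|x\cap A_{i+1}|\ge30r,\qquad |x\setminus A_{i+1}|\le4r .$$

By (7), the walk now only deletes elements until it enters $\mathcal R_{i+1}$. Since $1/5<e^{-3/2}<1/4$, deletion for time $3/2$ would leave at least $6r$ elements in $A_{i+1}$ and at most $r$ outside it. Such a set lies in $\mathcal R_{i+1}$. So the walk enters $\mathcal R_{i+1}$ by then, with $|x\cap A_{i+1}|\ge6r$.

Start at $x=A_1$. By a union bound, the walk visits $2^{\Omega(n)}$ regions with probability $1-2^{-\Omega(n)}$. ∎

## References

- [AZ] N. Amenta and G. M. Ziegler, Deformed products and maximal shadows of polytopes, *Contemp. Math.* 223 (1999).
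- [BP] J. Balogh and R. Pemantle, The Klee–Minty random edge chain moves with linear speed, *Random Structures Algorithms* 30 (2007); arXiv:math/0506626.
- [FHZ] O. Friedmann, T. D. Hansen and U. Zwick, Subexponential lower bounds for randomized pivoting rules for the simplex algorithm, STOC 2011.
- [FWK] J. Feldman, M. J. Wainwright and D. R. Karger, Using linear programming to decode binary linear codes, *IEEE Trans. Inform. Theory* 51 (2005).
- [GHZ] B. Gärtner, M. Henk and G. M. Ziegler, Randomized simplex algorithms on Klee–Minty cubes, *Combinatorica* 18 (1998).
- [GT] B. Gärtner and A. Thomas, The niceness of unique sink orientations, arXiv:1606.07709.
- [HPZ] T. D. Hansen, M. Paterson and U. Zwick, Improved upper bounds for Random-Edge and Random-Jump on abstract cubes, SODA 2014.
- [HZ] T. D. Hansen and U. Zwick, Random-Edge is slower than Random-Facet on abstract cubes, ICALP 2016.
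- [K] G. Kalai, A subexponential randomized simplex algorithm, STOC 1992.
- [MS] J. Matoušek and T. Szabó, RANDOM EDGE can be exponential on abstract cubes, *Adv. Math.* 204 (2006).
- [MSW] J. Matoušek, M. Sharir and E. Welzl, A subexponential bound for linear programming, *Algorithmica* 16 (1996).
- [S] D. A. Spielman, Linear-time encodable and decodable error-correcting codes, *IEEE Trans. Inform. Theory* 42 (1996).
- [SS] I. Schurr and T. Szabó, Finding the sink takes some time, *Discrete Comput. Geom.* 31 (2004).
- [SW] T. Szabó and E. Welzl, Unique sink orientations of cubes, FOCS 2001.
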